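# Chen's biharmonic conjecture for surfaces of arbitrary codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every surface immersed in $\mathbb R^m$ with harmonic mean curvature vector is minimal. The result is local and holds for every $m$, with no further hypothesis. We also show that it fails in Hilbert space. The proof averages a hypothetical counterexample over a real differential Galois group and continues the average to a pole of the mean curvature.

## 1. Introduction

An immersion $\Phi:M^n\to\mathbb R^m$ with mean curvature vector $H$ is *biharmonic* if $\Delta H=0$ for the induced metric. B.-Y. Chen [C1] conjectured that every biharmonic immersion is minimal. Bernard [B, §3.4] applied the conservation laws of the Willmore functional to this problem, noting that it was open "in particular for immersed surfaces in $\mathbb R^m$".

**Previous results.** The conjecture holds for curves [D]. For hypersurfaces it was proved in $\mathbb R^3$ by Chen and Jiang [C1, J], in $\mathbb R^4$ by Hasanis and Vlachos [HV], and in $\mathbb R^5$ and $\mathbb R^6$ by Fu, Hong and Zhan [FHZ]. In 2026 the hypersurface case was settled in all dimensions by Abraham (see the account in [FHY1]) and by Fu, Hong and Yang [FHY1].

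In higher codimension the known results require additional hypotheses, such as properness of the immersion [AM] or parallel normalized mean curvature vector [C2, FHY2]. Even for surfaces in $\mathbb R^4$, the conjecture was known only in special cases. These include simple rotational surfaces [M1], Wintgen ideal surfaces [M2] and, most recently, surfaces with flat normal bundle [FHY2].

**New results.** We settle the two-dimensional case.

**Theorem A.** *Let $\Phi:\Sigma^2\to\mathbb R^m$ be a smooth immersion of a surface, with $m$ arbitrary. If $\Delta H=0$, then $H=0$.*

**Corollary B.** *A biharmonic immersion $M^n\to\mathbb R^m$ whose Gauss map has rank at most two is minimal, for all $n$ and $m$.*

**Theorem C.** *There is a smooth immersion of a surface into a separable real Hilbert space with $\Delta H=0$ and $H$ nowhere zero.*

By Theorem C, any proof of Theorem A must use the finiteness of $m$. The general conjecture in dimension at least three and codimension at least two is not settled here.

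**Outline.** In a conformal coordinate, $X=\Phi_z$ and $\rho=|X|^2$ satisfy
$$X_{\bar z}=\rho H,\qquad X\cdot H=0 .$$
For fixed $H$ these equations are linear in $(X,\rho)$. We show that $X$ lies in a Picard–Vessiot extension of the field generated by the holomorphic and antiholomorphic germs (§3). The relation $\rho=|X|^2$ forces the orbit of $X$ under the real Galois group to be bounded. Averaging gives a nonzero *algebraic* solution of the linear equations with $|\tilde X|^2\le\tilde\rho$ (§4). This solution and the inequality can be continued, on an auxiliary algebraic variety, to a pole of $H$ (§§5–7). There they are incompatible (§8).

The hypersurface proof in [FHY1] also continues a local solution beyond its original domain, using a reduction to ordinary differential equations. We use no such geometric reduction.

## 2. Preliminaries

### 2.1. The equations

Until the end of §8, assume that $\Delta H=0$ and that $H\ne0$ at some point. In a conformal coordinate $z$ centred there,
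$$\Phi_{z\bar z}=|\Phi_z|^2H,\qquad H=f(z)+\overline{f(z)},$$
with $f$ holomorphic and $\mathbb C^m$-valued. This elliptic system has analytic coefficients, so $\Phi$ is real analytic [Mo]. We replace $\bar z$ by an independent variable $w$ and call the points $(z,\bar z)$ *real*.

Let $E$ be the field of meromorphic germs in $(z,w)$ at the base point. It has the involution $u^*(z,w)=\overline{u(\bar w,\bar z)}$, and $u$ is called *real* if $u^*=u$. A dot denotes the complex bilinear product on $\mathbb C^m$. Put
$$X=\Phi_z,\quad Y=X^*,\quad g=f^*,\quad H=f(z)+g(w),\quad Q=H\cdot H .$$
Then
$$X_w=Y_z=\rho H,\qquad X\cdot H=Y\cdot H=0,\qquad \rho=X\cdot Y. \tag{1}$$
Differentiating the middle equations gives
$$Q\rho=-g'\cdot X=-f'\cdot Y. \tag{2}$$
Both $Q$ and $\rho$ are positive at the base point, so $f$ is not constant. We may move the base point to any nearby real point.

### 2.2. Differential algebra

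Let $F=\ker\partial_w$ and $G=\ker\partial_z$ be the subfields of $E$ of germs depending only on $z$ and only on $w$. Put $R=F\otimes_{\mathbb C}G$.

**Lemma 1.** *The only $\partial_w$-stable ideals of $R$ are $0$ and $R$. The same holds for $\partial_z$, and for every localization of $R$.*

*Proof.* In a nonzero stable ideal choose $\sum_{i=1}^n a_i\otimes b_i\ne0$ with $n$ minimal. The $a_i$ are linearly independent over $\mathbb C$, and we may assume $b_1=1$. The $w$-derivative has fewer terms, so it vanishes. Thus all $b_i$ are constant, and the element is a nonzero member of $F$, hence a unit. The other assertions follow at once. ∎

In particular $R$ embeds in $E$. Let $K\subset E$ be its fraction field.

**Lemma 2.** *Let $D$ be a derivation of $E$ preserving a subring $O$ whose only $D$-stable ideals are $0$ and $O$. Let $N\subset E$ be a $D$-stable finite-dimensional vector space over $\operatorname{Frac}O$. Then $N$ has a largest finitely generated $D$-stable $O$-submodule $\Lambda$. It is stable under every derivation $\delta$ that commutes with $D$ and preserves $O$ and $N$.*

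*Proof.* The sum of two finitely generated $D$-stable submodules is another one. Choose such a submodule $\Lambda$ of maximal rank. If $\Lambda'\supset\Lambda$ is another, then $\{c\in O:c\Lambda'\subset\Lambda\}$ is a nonzero $D$-stable ideal, so $\Lambda'=\Lambda$. For the last assertion take $\Lambda'=\Lambda+\delta\Lambda$. ∎

We use the Kolchin–Ostrowski theorem [K] in the following form.

> **(KO)** Let $N\subset E$ be a subfield stable under $\partial_w$ and containing $F$. If elements $u_i\in E$ with $\partial_wu_i\in N$ are algebraically dependent over $N$, then a nontrivial $F$-linear combination of them lies in $N$. The same holds with $(\partial_z,G)$ in place of $(\partial_w,F)$.

### 2.3. Picard–Vessiot rings

Call $u\in E$ *finite* if its partial derivatives of all orders span a finite-dimensional $K$-space. Equivalently, $u$ satisfies a nontrivial linear differential equation over $K$ in $z$, and another in $w$. A finite germ remains finite at nearby base points.

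Given finitely many finite germs, take the $K$-span of all derivatives of these germs and of their conjugates. Choose a basis consisting of real elements. As a column, this basis solves an integrable linear system over $K$. The system has real coefficients with respect to the derivations $\partial_z+\partial_w$ and $i(\partial_z-\partial_w)$.

Move the base point to any nearby real point where the coefficients are holomorphic. Such points form an open dense set. Let $U$ be the fundamental matrix equal to the identity there, so that $U^*=U$. The constants of $E$ are $\mathbb C$, so
$$\mathcal P=K[U,1/\det U]\subset E$$
is a Picard–Vessiot ring. It contains the given germs, and all its elements are finite.

Let $\mathcal G$ be the group of $K$-automorphisms of $\mathcal P$ commuting with both derivations. We use the following standard facts [PS, §§1.3–1.4 and Appendix D].

* **(PV1)** The formula $\sigma U=Uc_\sigma$ identifies $\mathcal G$ with a linear algebraic group over $\mathbb C$. Every orbit in $\mathcal P$ spans a finite-dimensional algebraic representation of $\mathcal G$ over $\mathbb C$.
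* **(PV2)** The fixed field of $\mathcal G$ in $\operatorname{Frac}\mathcal P$ is $K$.
* **(PV3)** $\operatorname{Spec}\mathcal P$ is a $\mathcal G$-torsor over $K$. In particular, the only $\mathcal G$-stable ideals of $\mathcal P$ are $0$ and $\mathcal P$.

The automorphism $u\mapsto(\sigma(u^*))^*$ has matrix $\overline{c_\sigma}$. Hence $\mathcal G$ is defined over $\mathbb R$, and the elements of $\mathcal G(\mathbb R)$ commute with the involution. The Zariski closure of $\mathcal G(\mathbb R)$ contains the identity component of $\mathcal G$. An element fixed by $\mathcal G(\mathbb R)$ therefore has a finite $\mathcal G$-orbit, and (PV2) gives:

* **(PV4)** Every element of $\mathcal P$ fixed by $\mathcal G(\mathbb R)$ is algebraic over $K$.

## 3. The germ $X$ is finite

Let $\mathcal D\subset E$ consist of the germs that are finite at a dense set of real points near the base point. Finiteness is an open condition, so $\mathcal D$ is a $K$-algebra. It is stable under both derivations and the involution. Put $L=\operatorname{Frac}\mathcal D$.

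By (1) and (2), the $K$-span of the entries of $X$ is $\partial_w$-stable and contains $\rho$. The $K$-span of the entries of $Y$ is $\partial_z$-stable and also contains $\rho$. So $\rho$ is finite, and
$$X_w=Y_z\in\mathcal D^m. \tag{3}$$

**Lemma 3.** *If $u\in L$ and $u_w\in\mathcal D$, then $u\in\mathcal D$.*

*Proof.* At a dense set of nearby base points there is a ring $\mathcal P$ as in §2.3 with $u\in\operatorname{Frac}\mathcal P$ and $u_w\in\mathcal P$. The elements $(\sigma u)_w$, $\sigma\in\mathcal G$, span a finite-dimensional $\mathbb C$-space. Since $\ker\partial_w=F\subset K$, the elements $\sigma u$ span a finite-dimensional $K$-space $J$. The ideal $\{q\in\mathcal P:qJ\subset\mathcal P\}$ is nonzero and $\mathcal G$-stable. By (PV3) it contains $1$, so $u\in\mathcal P$. ∎

**Proposition 4.** $X\in\mathcal D^m$.

*Proof.* Among the entries of the vectors $\partial_w^jY$, $j\ge0$, choose a maximal family $(y_i)$ that is $G$-linearly independent modulo $L$. By (3), $\partial_zy_i\in L$. By (KO), the $y_i$ are algebraically independent over $L$. The field $N=L(y_1,y_2,\dots)$ contains the entries of $Y$. It is stable under both derivations, because there are finite sums
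$$\partial_wy_j\equiv\sum_i\gamma_{ji}y_i \pmod L,\qquad\gamma_{ji}\in G.$$

*Claim: if $u\in N$ and $u_w\in\mathcal D$, then $u\in\mathcal D$.*

Let $\partial_i=\partial/\partial y_i$, an $L$-linear derivation of $N$. Evaluating on $L$ and on the $y_j$ shows that
$$[\partial_i,\partial_z]=0,\qquad[\partial_i,\partial_w]=\sum_j\gamma_{ji}\partial_j .$$
Since $u_w\in L$, we obtain $\partial_w(\partial_iu)=-\sum_j\gamma_{ji}\partial_ju$. Thus the finitely many nonzero $\partial_iu$ form a solution of a linear system in $w$ whose coefficients do not depend on $z$. All $z$-derivatives of this solution solve the same system, and the solution space is finite-dimensional over $F$. Hence a nonzero operator $P\in F[\partial_z]$ annihilates every $\partial_iu$.

It follows that $\partial_i(Pu)=0$ for all $i$, so $Pu\in L$. Also $(Pu)_w=Pu_w\in\mathcal D$, so $Pu\in\mathcal D$ by Lemma 3. Wherever $Pu$ and $u_w$ are finite, $u$ satisfies a linear equation in each variable. This proves the claim.

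Now consider the $F$-subspace $\{a\in F^m:a\cdot X\in\mathcal D\}$. Choose a basis $a_1,\dots,a_m$ of $F^m$ such that $a_{r+1},\dots,a_m$ span this subspace. Let $s_1,\dots,s_m$ be the dual basis and put $u_i=a_i\cdot X$. Then
$$X=\sum_{i=1}^ru_is_i+d,\qquad d\in\mathcal D^m .$$
The elements $u_1,\dots,u_r$ are $F$-linearly independent modulo $\mathcal D$, and their $w$-derivatives lie in $\mathcal D$. By the claim and (KO), they are algebraically independent over $N$. The identity
$$\sum_{i=1}^ru_i\,(s_i\cdot Y)=\rho-d\cdot Y\in N$$
therefore forces $s_i\cdot Y=0$ for $i\le r$. Substituting $Y=X^*$ gives
$$\sum_{j=1}^r(s_i\cdot s_j^*)\,u_j^*\in\mathcal D\qquad(1\le i\le r).$$
At a generic real point, $(s_i\cdot s_j^*)$ is the Hermitian Gram matrix of independent vectors. It is therefore invertible over $K$. So $u_j^*$, and hence $u_j$, lies in $\mathcal D$ for $j\le r$. This is possible only if $r=0$. ∎

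## 4. Averaging

Move the base point so that the entries of $X$ and $Y$ lie in a ring $\mathcal P$ as in §2.3. From now on the base point is fixed. Let $M\subset\mathcal P$ be the finite-dimensional $K$-space spanned by $1$ and all derivatives, of order $\geq 0$, of the entries of $X$ and $Y$.

Let $\mathcal B\subset\mathcal P$ be the set of elements whose $\mathcal G(\mathbb R)$-orbit is bounded in its finite-dimensional span. This is a $K$-algebra, stable under both derivations and the involution.

**Lemma 5.** $M\subset\mathcal B$.

*Proof.* For $\sigma\in\mathcal G(\mathbb R)$ we have $\sigma Y=(\sigma X)^*$. Applying $\sigma$ to (1) and (2), we find at real points
$$|\sigma X|^2=\sigma\rho=-\frac{g'\cdot\sigma X}{Q},\qquad\text{hence}\qquad|\sigma X|\le\frac{|g'|}{Q}. \tag{4}$$
The entries of all the $\sigma X$ span a finite-dimensional $\mathbb C$-space. Choose a small closed disc of real points near which a basis of this space is holomorphic. The supremum over the disc is a norm on the space, and (4) bounds the orbit in this norm. So $X\in\mathcal B^m$, and the lemma follows. ∎

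On each finite-dimensional invariant subspace of $\mathcal B$, the image of $\mathcal G(\mathbb R)$ has compact closure. Integration against its Haar probability measure defines a projection $\mathbb E$ of $\mathcal B$ onto the $\mathcal G(\mathbb R)$-invariants. The map $\mathbb E$ is $K$-linear and commutes with both derivations and the involution. Its values are algebraic over $K$ by (PV4).

Put $\tilde X=\mathbb EX$ and $\tilde\rho=\mathbb E\rho$. Then
$$\tilde X_w=\tilde\rho H,\qquad Q\tilde\rho=-g'\cdot\tilde X,\qquad\tilde X\ne0. \tag{5}$$
For the last assertion, note that $\tilde\rho$ is the Haar average of a continuous family of functions that are nonnegative at real points, one of which is $\rho$. Thus $\tilde\rho\neq0$, and the second equation gives $\tilde X\ne0$.

We next encode the inequality $|\tilde X|^2\le\tilde\rho$ in a form that survives continuation. Apply Lemma 2 to $R[1/Q]$, $\partial_w$ and $M$. The resulting module is also $\partial_z$-stable. By the symmetric statement, it equals the module obtained from $\partial_z$, so it is stable under the involution. By (1) and (2) it contains $1$ and the entries of $X$.

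Choose a column $e$ of real generators of this module that includes $1$ and the entries of $(X+Y)/2$ and $(X-Y)/2i$. Then $e_w=Be$ for a matrix $B$ over $R[1/Q]$. Define
$$\Gamma=\mathbb E(ee^{T}),\qquad\text{so that}\qquad\Gamma_w=B\Gamma+\Gamma B^{T}. \tag{6}$$
The matrix $\Gamma$ is real, symmetric and algebraic over $K$. It is positive semidefinite at generic real points near the base point, being an average of such matrices.

The function $\tilde\rho$ and the entries of $\tilde X$ are constant linear combinations of entries of $\Gamma$. Summing the $2\times2$ principal minors that pair the generator $1$ with the entries of $(X+Y)/2$ and $(X-Y)/2i$ gives the pointwise implication
$$\Gamma\text{ real and positive semidefinite}\quad\Longrightarrow\quad\tilde\rho\in\mathbb R\ \text{ and }\ |\tilde X|^2\le\tilde\rho. \tag{7}$$

**Lemma 6.** *Let $r$ be the rank of $\Gamma$ over $E$. The $r\times r$ minors of $\Gamma$ generate the unit ideal of $R[1/Q,\Gamma]$.*

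*Proof.* By (6), they generate a $\partial_w$-stable ideal. This ideal is nonzero. Since the ring is a domain algebraic over $R[1/Q]$, the ideal meets $R[1/Q]$ nontrivially. Apply Lemma 1. ∎

## 5. Poles and ramification

In this section $\mathfrak p$ is a prime ideal of $R$ such that $R_{\mathfrak p}$ is a discrete valuation ring, with uniformizer $\tau$. By Lemma 1, $\tau_z$ and $\tau_w$ are units of $R_{\mathfrak p}$. Call $u\in E$ *regular at $\mathfrak p$* if all $\partial_w^ju$, $j\ge0$, lie in one finitely generated $R_{\mathfrak p}$-module.

**Lemma 7.** *If $u$ is algebraic over $K$ and regular at $\mathfrak p$, then $K(u)$ is unramified over $\mathfrak p$, and $u$ has no pole over $\mathfrak p$.*

*Proof.* Fix a place of $K(u)$ over $\mathfrak p$, normalized by $\operatorname{ord}\tau=1$. The residue characteristic is zero. Hence the completion embeds in $K^{\rm u}(\tau^{1/n})$ for some $n$ and some finite unramified extension $K^{\rm u}$ of the completion of $K$. The derivation $\partial_w$ extends to these fields and preserves the valuation ring of $K^{\rm u}$.

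The decomposition $\bigoplus_{j=0}^{n-1}K^{\rm u}\tau^{j/n}$ is preserved by $\partial_w$. If a component of $u$ has order $\mu\notin\{0,1,2,\dots\}$, then its $i$-th derivative has order $\mu-i$ for every $i$. But the orders of the derivatives of $u$ are bounded below. So $u$ lies in the valuation ring of $K^{\rm u}$. ∎

**Lemma 8.** *The entries of $\Gamma$ are regular at $\mathfrak p$ if $Q\notin\mathfrak p$. The entries of $\tilde X$, and hence those of $\tilde X_w$, are regular at $\mathfrak p$ if $Q\notin\mathfrak p$, and also in each of the following cases:*

* *(i) $\operatorname{ord}_{\mathfrak p}Q=1$;*
* *(ii) $\operatorname{ord}_{\mathfrak p}Q=2$ and $H\equiv0 \pmod{\mathfrak p}$.*

*Proof.* The statements for $Q\notin\mathfrak p$ follow from (6). In the other cases it suffices to prove that $X$ is regular. Indeed, its derivatives then generate a finitely generated submodule of $M$, to which we can apply $\mathbb E$.

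*Case (ii).* Write $H=\tau H_1$. Then $H_1\cdot H_1$ is a unit and $X\cdot H_1=0$. Differentiating this relation and using (1) gives
$$X_w=-\frac{(\partial_wH_1)\cdot X}{H_1\cdot H_1}\,H_1 .$$
This linear system has coefficients in $R_{\mathfrak p}$, so $X$ is regular.

*Case (i).* Here we need the nonlinear relation $\rho=X\cdot Y$. Let $\pi=\sqrt Q\in E$ and $O=R_{\mathfrak p}[\pi]$. This is a discrete valuation ring with uniformizer $\pi$, in which $Q_z$ and $Q_w$ are units. The derivations
$$D=\frac{2\pi}{Q_w}\partial_w,\qquad\delta=\partial_z-\frac{Q_z}{Q_w}\partial_w$$
preserve $O$. They commute, because $Dz=\delta\pi=0$ and $D\pi=\delta z=1$. Since $D\pi=1$, Lemma 2 applies to $O$, $D$ and $N=M+\pi M$. Let $\Lambda$ be the resulting module.

The module $\Lambda$ is stable under $\delta$, and hence under
$$D'=\frac{2\pi}{Q_z}\partial_z=D+\frac{2\pi}{Q_z}\delta .$$
Interchanging $z$ and $w$ shows that $\Lambda$ is also the largest finitely generated $D'$-stable submodule of $N$. Moreover:

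$(\dagger)$ *An element of $N$ that is a polynomial over $O$ in elements of $\Lambda$ belongs to $\Lambda$.*

Indeed, such polynomials of bounded degree form a finitely generated $D$-stable module, and so does the intersection of that module with $N$.

Put $b=g'\cdot H=Q_w/2$, $x=g'\cdot X=-Q\rho$ and $X^\flat=X-xH/b$. From (1) we have $x_w=g''\cdot X+\rho b$, and therefore
$$(\pi x)_w=\pi\,g''\cdot X,\qquad X^\flat_w=-(g''\cdot X)\,H/b-x\,(H/b)_w .$$
The $O$-module generated by $\pi x$ and the entries of $X^\flat$ contains the entries of $\pi X$. By these formulas it is $D$-stable. Thus $X^\flat$ and $\pi X$ have entries in $\Lambda$. By symmetry, so does $\pi Y$.

Now $(\dagger)$ gives
$$x=-(\pi X)\cdot(\pi Y)\in\Lambda .$$
Hence $X=X^\flat+xH/b\in\Lambda^m$, and likewise $Y\in\Lambda^m$.

Suppose that all derivatives of $X$ and $Y$ of order at most $n$ lie in $\Lambda^m$. By $(\dagger)$, so do those of $X_w=Y_z=(X\cdot Y)H$. Since $\delta\Lambda\subset\Lambda$, an element $u\in\Lambda$ satisfies $u_w\in\Lambda$ if and only if $u_z\in\Lambda$. So all derivatives of $X$ and $Y$ of order $n+1$ lie in $\Lambda^m$. By induction, $X$ is regular. ∎

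## 6. An algebraic model

Choose a finitely generated $\mathbb C$-algebra $A\subset F$ containing the entries of $f$ and $f'$. It need not be stable under differentiation. Write $A^*\subset G$ for its image under the involution, and put
$$F_1=\operatorname{Frac}A,\qquad G_1=\operatorname{Frac}A^*,\qquad K_1=\operatorname{Frac}(A\otimes A^*).$$
By adjoining finitely many elements to $A$, we arrange that:

* **(a)** $[K_1(\Gamma):K_1]=[K(\Gamma):K]<\infty$, so that $K_1(\Gamma)$ and $K$ are linearly disjoint over $K_1$;
* **(b)** the minors in Lemma 6 generate the unit ideal of $(A\otimes A^*)[1/Q,\Gamma]$.

Let $V=\operatorname{Spec}A$ and $W=V\times\overline V=\operatorname{Spec}(A\otimes A^*)$. We identify varieties with their sets of complex points. The real points of $W$ are the pairs $(v,\bar v)$, and there $Q=4|\operatorname{Re}f(v)|^2$.

Let $W_\Gamma$ and $W_X$ be the normalizations of $W$ in $K_1(\Gamma)$ and in its subfield $K_1(\tilde X)$. By (5), the latter field contains $\tilde\rho$ and the entries of $\tilde X_w$.

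We may shrink $V$ by localizing $A$. A prime divisor of $W$ that does not dominate both factors is the preimage of a divisor in one factor. We can therefore assume:

* **(c)** $V$ is smooth, and every prime divisor of $W$ over which $W_\Gamma$ ramifies, or over which $\Gamma$ or $\tilde X_w$ has a pole, dominates both factors.

If $\mathbb C(f)$ has transcendence degree one, let $C$ be the smooth projective curve whose function field is the algebraic closure of $\mathbb C(f)$ in $F_1$. In that case we also shrink $V$ so that:

* **(d)** the natural map $\varphi:V\to C$ is a smooth morphism with connected fibres.

Call an open set $\mathcal U\subset W$, in the classical topology, *admissible* if every irreducible component of $\{Q=0\}$ meeting it is of one of two types. Either $Q$ vanishes to order one along the component, or $Q$ vanishes to order two and $H$ vanishes along it.

**Lemma 9.** *Over $\{Q\ne0\}$, the map $W_\Gamma\to W$ is a finite unramified covering on which $\Gamma$ is holomorphic of constant rank. Over an admissible set, $W_X\to W$ is a finite unramified covering on which $\tilde X$ and $\tilde X_w$ are holomorphic.*

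*Proof.* Let $Z\subset W$ be a prime divisor dominating both factors, and let $\tau$ be a uniformizer of its local ring. Since $R$ is free over $F_1\otimes G_1$, there are primes of $R$ lying over $Z$. Choose a minimal one, $\mathfrak p$.

By generic smoothness, $R$ is the directed union of rings $A'\otimes A'^*$ with $A'\subset F$ smooth over $A$, and $R$ is flat over each of them. By going-down, $\mathfrak p$ contracts in each to a minimal prime over $Z$. By smoothness, the corresponding local ring is a discrete valuation ring with uniformizer $\tau$. Hence $R_{\mathfrak p}$ is also a discrete valuation ring with uniformizer $\tau$.

By (a), every place of $K_1(\Gamma)$ over $Z$ is induced by a place of $K(\Gamma)$ over $\mathfrak p$. The same holds for $K_1(\tilde X)$ and $K(\tilde X)$. Lemmas 7 and 8, together with (c), now show that no branch divisor or polar divisor meets the sets in the statement.

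The coverings are unramified there by purity of the branch locus: a finite normal cover of a smooth variety can branch only along divisors [SGA, X.3.1]. The functions are holomorphic by normality. The rank of $\Gamma$ is constant by (b). ∎

**Lemma 10.** *There is a connected component $\Omega$ of $\{v\in V:\operatorname{Re}f(v)\ne0\}$ with the following property. There is a nonempty covering space $\Omega'\subset W_\Gamma$ of $\{(v,\bar v):v\in\Omega\}$ on which $\tilde\rho$ is real and $|\tilde X|^2\le\tilde\rho$.*

*Proof.* The involution of $K_1(\Gamma)$ induces an antiholomorphic involution of $W_\Gamma$. The coordinate ring of $W_\Gamma$ is a finitely generated subring of $E$. Evaluating its elements at a generic real point near the base point gives a point of $W_\Gamma$. This point is fixed by the involution, and there $Q>0$ and $\Gamma\ge0$. Let it lie over $(v_0,\bar v_0)$.

Let $\Omega$ be the component containing $v_0$. Let $\Omega'$ be the component, through the chosen point, of the preimage of $\{(v,\bar v):v\in\Omega\}$. By uniqueness of path lifting, the involution fixes $\Omega'$ pointwise. Thus $\Gamma$ is a continuous real symmetric matrix of constant rank on the connected set $\Omega'$. Its signature is constant, so $\Gamma\ge0$ on $\Omega'$. Apply (7). ∎

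## 7. Reaching a pole of $H$

By resolution of singularities, choose a smooth projective variety $\hat V\supset V$ on which $[1:f:f\cdot f]$ extends to a morphism to $\mathbb P^{m+1}$.

Through every point of $\hat V$ there is a Zariski dense holomorphic arc $\gamma(t)$. For example, in algebraic local coordinates centred at the point take $x_j=e^{\lambda_jt}-1$, with the $\lambda_j$ linearly independent over $\mathbb Q$. Such an arc lies in $V$ for small $t\ne0$, and it embeds $F_1$ in the field of convergent Laurent series in $t$.

A *sector* is a nonempty set $\{0<|t|<\varepsilon,\ \theta_1<\arg t<\theta_2\}$.

**Proposition 11.** *There are a Zariski dense arc $\gamma$ and a sector $S$ such that:*

1. *$f(\gamma(t))$ has a pole at $t=0$;*
2. *$\gamma(S)\subset\Omega$;*
3. *the map $(t,s)\mapsto(\gamma(t),\overline{\gamma(\bar s)})$ sends some punctured bidisc $\{0<|t|,|s|<\varepsilon\}$ into an admissible set.*

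*Proof.* Since $f$ is not constant, $\mathbb C(f)$ has transcendence degree at least one.

**Case 1: transcendence degree at least two.** We first show that $\{\operatorname{Re}f=0\}$ has real codimension at least two in $V$. Otherwise it contains a piece of smooth real hypersurface. Along this hypersurface $df$ vanishes on the maximal complex tangent subspace, so $df$ has rank at most one. This is impossible, because $df$ has rank at least two outside a proper complex subvariety. Therefore $\Omega=\{\operatorname{Re}f\ne0\}$.

The image of $\hat V$ in $\mathbb P^{m+1}$ has dimension at least two. It meets the hyperplane where the first coordinate vanishes in a set of positive dimension, hence in a point other than $[0:0:1]$. Take $\gamma$ through a preimage of such a point. Then
$$f(\gamma(t))=at^{-k}+\cdots,\qquad(f\cdot f)(\gamma(t))=O(t^{-k}),$$
with $a\ne0$ and $k\ge1$. Consequently
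$$Q=f\cdot f+2f\cdot g+g\cdot g=(ts)^{-k}\bigl(2|a|^2+O(|t|+|s|)\bigr).$$
All three assertions follow, with the admissible set $\{Q\ne0\}$.

**Case 2: transcendence degree one.** Now $f$ is a meromorphic map on $C$. By Stein factorization, $\varphi$ extends to a surjective morphism $\hat V\to C$. By (d), $\Omega=V\cap\varphi^{-1}(\Omega_0)$, where $\Omega_0$ is a component of the set of points of $C$ at which $f$ has no pole and $\operatorname{Re}f\ne0$.

The function $|\operatorname{Re}f|^2$ is subharmonic and nonconstant on $\Omega_0$. It vanishes at all boundary points other than poles. By the maximum principle, the closure of $\Omega_0$ contains a pole $p$ of $f$, say of order $\kappa$.

Choose a coordinate $\zeta$ at $p$ in which one entry of $f$ equals $\zeta^{-\kappa}$. Near $p$, the set $\{\operatorname{Re}f=0\}$ lies in finitely many rays, so $\Omega_0$ contains a sector at $p$. Any Zariski dense arc through a point of $\varphi^{-1}(p)$ therefore satisfies assertions 1 and 2.

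For assertion 3, use coordinates $(\zeta,\omega)$ at $(p,\bar p)\in C\times\overline C$. Since $\varphi$ is smooth on $V$, it suffices to prove the following:

> Each branch of $\{Q=0\}$ through the origin, other than the axes, is either simple, or is double and has $H=0$ along it.

Write $f=a_0\zeta^{-\kappa}+\cdots$, and let $\lambda\le2\kappa$ be the pole order of $f\cdot f$, with $\lambda=0$ if there is no pole.

*If $\lambda\le\kappa$*, there are no such branches, by the computation in Case 1.

*If $\kappa<\lambda<2\kappa$*, the Newton diagram of $Q$ has vertices $(-\lambda,0)$, $(-\kappa,-\kappa)$ and $(0,-\lambda)$. No other exponent of $Q$ lies on its two compact edges. Both edge polynomials are binomials, so their nonzero roots are simple. Hence all branches are simple.

*If $\lambda=2\kappa$*, put $c=a_0\cdot a_0\neq0$. The holomorphic function $(\zeta\omega)^{2\kappa}Q$ has lowest homogeneous part
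$$c\,\omega^{2\kappa}+2|a_0|^2\zeta^\kappa\omega^\kappa+\bar c\,\zeta^{2\kappa}.$$
If $|c|<|a_0|^2$, this defines $2\kappa$ distinct lines, and all branches are simple. If $|c|=|a_0|^2$, it defines $\kappa$ double lines $\omega=\eta\zeta$ with $|\eta|=1$.

In the last situation a multiple branch must be smooth, of multiplicity exactly two, and the only branch tangent to its line. The involution $(\zeta,\omega)\mapsto(\bar\omega,\bar\zeta)$ preserves $\{Q=0\}$ and this line, so it preserves the branch. An antiholomorphic involution of a smooth curve germ fixes a real curve. On that real curve $|H|^2=Q=0$. So $H$ vanishes identically on the branch. ∎

## 8. Proof of Theorem A

Take $\gamma$ and $S$ from Proposition 11, and pull the covering $W_X\to W$ back to the punctured bidisc. After a substitution $(t,s)\mapsto(t^n,s^n)$, and a corresponding change of sector, this covering is trivial.

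Lift the map $t\mapsto(\gamma(t),\overline{\gamma(t)})$, $t\in S$, to the space $\Omega'$ of Lemma 10. Choose the sheet of the trivial covering that contains the projection of this lift to $W_X$.

On this sheet $\tilde X$ and $T:=\tilde X_w=\tilde\rho H$ are holomorphic functions on the punctured bidisc, by Lemma 9. They are algebraic over the meromorphic germs at the origin, so they extend meromorphically. Thus
$$\tilde X,\ T\in\mathbb C\{t,s\}[1/(ts)]^m, \tag{8}$$
and
$$\tilde\rho\text{ and }T\text{ are real and }|\tilde X|^2\le\tilde\rho\quad\text{at }(t,\bar t),\ t\in S. \tag{9}$$

We use two elementary facts about a series $u=\sum u_{ij}t^is^j$ in $\mathbb C\{t,s\}[1/(ts)]$.

* **(L1)** If $u(t,\bar t)=O(|t|^\nu)$ on a sector, then $u_{ij}=0$ whenever $i+j<\nu$.
* **(L2)** If $u(t,\bar t)$ is real on a sector and $\operatorname{ord}_tu\ge\nu$, then $u(t,\bar t)=O(|t|^{2\nu})$.

The first holds because a nonzero trigonometric polynomial cannot vanish on an interval. For the second, reality gives $u_{ij}=\overline{u_{ji}}$, so also $\operatorname{ord}_su\ge\nu$.

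**Differentiating the expansion.** The variable $s$ need not be related to $w$, so we must explain how $\partial_w$ acts on these series.

Since $\gamma$ is Zariski dense, it gives embeddings $F_1\subset\mathbb C((t))$ and $G_1\subset\mathbb C((s))$. The chosen sheet gives an embedding $K_1(\tilde X)\subset\mathbb C((s))((t))$ extending $K_1\subset G_1((t))$. By the Newton–Puiseux theorem, its image lies in $G_2((t))$, where $G_2$ is the algebraic closure of $G_1$ in $\mathbb C((s))$.

Embed $G_2$ over $G_1$ into an algebraic closure $G^{\rm a}$ of $G$. The derivation $\partial_w$ extends uniquely to $G^{\rm a}$, with constants $\mathbb C$. We denote it by a prime.

By the linear disjointness in (a), the embeddings of $K_1(\tilde X)$ and $\operatorname{Frac}(F_1\otimes G)$ into $G^{\rm a}((t))$ extend to their compositum in $E$. On $\operatorname{Frac}(F_1\otimes G)$, the derivation $\partial_w$ corresponds to differentiation of the coefficients. The same is then true on the compositum, which is an algebraic extension. So (5) holds in $G^{\rm a}((t))$, with $\partial_w$ acting on coefficients.

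Write
$$f=at^{-k}+\cdots,\qquad g=\bar as^{-k}+\cdots,\qquad\tilde X=t^\alpha\xi+O(t^{\alpha+1}),$$
where $k\ge1$, $0\ne a\in\mathbb C^m$ and $0\ne\xi\in G_2^m$. There are two cases.

**Case I: $\operatorname{ord}_t(f\cdot f)<-k$.** Then $\operatorname{ord}_tQ\le-k-1$. By (5), $\operatorname{ord}_t\tilde\rho\ge\alpha+k+1$ and $\operatorname{ord}_tT\ge\alpha+1$. Since $T=\tilde X_w$, we get $\xi'=0$. So $\xi$ is a nonzero constant vector, and the monomial $t^\alpha s^0$ occurs in $\tilde X$.

On a smaller sector we have $|H|\ge1$. There, (9) and (L2) give
$$|\tilde X|^2\le\tilde\rho\le|T|=O(|t|^{2\alpha+2}).$$
By (L1), every monomial of $\tilde X$ has total degree at least $\alpha+1$. This is a contradiction.

**Case II: $\operatorname{ord}_t(f\cdot f)\ge-k$.** Then $Q$ is $(ts)^{-k}$ times a unit of $\mathbb C\{t,s\}$. By (5) and (8), $\tilde\rho$ belongs to $\mathbb C\{t,s\}[1/(ts)]$ and $\operatorname{ord}_t\tilde\rho\ge\alpha+k$. By (9), (L2) and (L1),
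$$\text{every monomial of $\tilde X$ has total degree at least }\alpha+k. \tag{10}$$

The coefficient of $t^{-k}$ in $Q$ is $q=c+2a\cdot g$ for some constant $c$. Since $a\cdot\bar a>0$, we have $\operatorname{ord}_sq=-k$. Taking the coefficient of $t^\alpha$ in $\tilde X_w=-(g'\cdot\tilde X)H/Q$ gives
$$\xi'=-\frac{g'\cdot\xi}{q}\,a. \tag{11}$$

Suppose that a linear form $\ell$ on $\mathbb C^m$ satisfies $\ell(a)=0$ and $\ell(\xi)\ne0$. By (11), $\ell(\xi)$ is a nonzero constant. Then $t^\alpha s^0$ occurs in $\tilde X$, contrary to (10).

Hence $\xi=\psi a$ with $0\ne\psi\in G_2$. Equation (11) becomes $\psi'/\psi=-q'/(2q)$. So $\psi^2q$ is a nonzero constant, and $\operatorname{ord}_s\psi=k/2$. Thus $\tilde X$ contains a monomial of total degree $\alpha+k/2$, again contrary to (10).

Both cases are impossible, so $H$ vanishes identically. ∎

## 9. Proofs of Corollary B and Theorem C

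**Proof of Corollary B.** Suppose $H\ne0$ on an open set. We may assume that the relative nullity distribution $\mathcal N$, the kernel of the second fundamental form $h$, has constant rank there. By hypothesis $\dim\mathcal N^\perp\le2$.

We use the standard theory of relative nullity [DT, Chapter 7]. The leaves of $\mathcal N$ are open subsets of affine subspaces, along which the tangent space is constant. For $v\in\mathcal N$, let $C_v$ be the splitting tensor, an endomorphism of $\mathcal N^\perp$. The form $h(C_v\,\cdot,\cdot)$ is symmetric, and along the line in direction $v$,
$$nH(t)=\operatorname{tr}h\bigl((I-tC_v)^{-1}\cdot,\cdot\bigr).$$

The tangential part of $\Delta H=0$, in an orthonormal frame $(e_i)$, is
$$2\sum_ih(e_i,v)\cdot\nabla^\perp_{e_i}H+\tfrac n2\,v(|H|^2)=0.$$
The sum vanishes for $v\in\mathcal N$. So the rational function $|H(t)|^2$ is a nonzero constant.

If $C_v$ were invertible, $H(t)$ would tend to $0$ as $t\to\infty$. Thus $C_v$ has rank at most one, and with $c=\operatorname{tr}C_v$,
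$$nH(t)=nH(0)+\frac{t}{1-ct}\operatorname{tr}h(C_v\,\cdot,\cdot).$$
Boundedness forces the last trace to vanish. Each scalar component of $h(C_v\,\cdot,\cdot)$ is then symmetric, traceless and of rank at most one, hence zero. So the image of $C_v$ lies in $\mathcal N\cap\mathcal N^\perp=0$.

An immersion with vanishing splitting tensor is locally a cylinder, here over a surface or a curve. That surface, or the product of that curve with a line, is biharmonic and not minimal. This contradicts Theorem A. ∎

**Proof of Theorem C.** For $u>0$ and a real parameter $c$, define
$$\beta(u)=-e^u\int_u^\infty\frac{e^{-2v}}{v}\,dv,\qquad\chi(u)=e^{-u}\Bigl(c+\int_0^ue^v\beta(v)\,dv\Bigr).$$
Then $\chi'+\chi=\beta$ and $\chi''-\chi=e^{-u}/u$. The function $\chi$ and all its derivatives decay exponentially at infinity. Near $0$ we have $\chi=O(1)$, $\chi'=O(|\log u|)$, and $\chi^{(j)}=O(u^{1-j})$ for $j\ge2$.

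The integral
$$\int_0^\infty(\chi'^2-\chi^2)\,du=\int_0^\infty(\beta^2-2\chi\beta)\,du$$
is an affine function of $c$ with slope $-2\int_0^\infty e^{-u}\beta\,du>0$. Choose $c$ so that it vanishes, and put $\mu=\int_0^\infty\chi^2\,du=\int_0^\infty\chi'^2\,du>0$.

Regard $L^2((0,\infty),dk;\mathbb C)$ as a real Hilbert space. On the half-plane $y>0$ define
$$\Phi(x,y)(k)=\frac{\chi(ky)e^{ikx}-\chi(k)}{k}.$$
By the estimates above and dominated convergence, $\Phi$ is a smooth map into this space. Its first derivatives are $\Phi_x=i\chi(ky)e^{ikx}$ and $\Phi_y=\chi'(ky)e^{ikx}$. They are orthogonal, and both have squared norm $\mu/y$. So $\Phi$ is an immersion with induced metric $\mu y^{-1}(dx^2+dy^2)$, and
$$2H=\frac y\mu(\Phi_{xx}+\Phi_{yy})=\frac1\mu\,e^{ik(x+iy)} .$$
This vector is nowhere zero. It is holomorphic in $x+iy$, so $\Delta H=0$. ∎
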